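\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ubd}{\overline{\dim}_B}
\newcommand{\lbd}{\underline{\dim}_B}

\begin{document}

\title[Dimension of a hyperbolic set and of its slices]{The dimension of a hyperbolic set need not be the sum of the dimensions of its slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
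We disprove the conjecture of Hasselblatt and Schmeling that the dimension of a hyperbolic set is obtained by adding the dimensions of its stable and unstable slices. For every finite $r$ we construct a $C^r$ horseshoe in dimension 3, the lowest possible, whose Hausdorff and box-counting dimensions both exceed the conjectured value, whichever slices are used. Its stable slices do not all have the same dimension. In higher dimensions both forms of the conjecture fail for affine horseshoes, and the Hausdorff dimension of such a horseshoe can be arbitrarily large while that of every slice is arbitrarily small.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the dimension theory of dynamical systems is to compute the fractal dimension of a hyperbolic set. A locally maximal hyperbolic set $\Delta$ is homeomorphic, near each point $p$, to the product of its slices $\Delta^s(p)=\Delta\cap W^s_{loc}(p)$ and $\Delta^u(p)=\Delta\cap W^u_{loc}(p)$, and the usual approach is to study the two slices separately and add the results.

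On surfaces this is justified by the work of McCluskey and Manning \cite{MM} and of Palis and Viana \cite{PV}, and it remains correct for conformal hyperbolic sets \cite{Barreira}. For measures no conformality is needed: Barreira, Pesin and Schmeling \cite{BPS} proved that the dimension of every ergodic hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism is the sum of its stable and unstable dimensions. Among non-conformal sets, Bothe \cite{Bothe} obtained the sum formula for thin three-dimensional solenoids under a transversality condition, and Simon \cite{Simon} treated the Smale--Williams solenoid.

Hasselblatt and Schmeling \cite{HS} proposed that this is a general fact. We state their conjecture in the form recorded in \cite{MPR,BS}.

\begin{conjecture}
If $\Delta$ is a hyperbolic set and $\dim$ denotes either the Hausdorff dimension or the upper box dimension, then
\begin{equation}\label{sum}
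\dim\Delta=\dim\Delta^s(p)+\dim\Delta^u(p).
\end{equation}
\end{conjecture}

They verified it for a class of three-dimensional solenoids. Mohammadpour, Przytycki and Rams \cite{MPR} extended this to nonlinear thin solenoids, and Bortolotti and Silva \cite{BS} to a class of intrinsically transversal solenoids in higher dimensions. In these works all stable slices turn out to have the same dimension. Further dimension formulas have been proved for analytic solenoids \cite{Ren}, for typical linear solenoids \cite{GPU} and for generic surface repellers \cite{LPTX}.

Several other features of the conformal theory are known to break down. Das and Simmons \cite{DS} found a self-affine sponge whose Hausdorff dimension exceeds the supremum of the dimensions of its invariant measures. The box dimension may fail to exist for invariant sets of expanding maps \cite{Jurga}, for attractors of bi-Lipschitz iterated function systems \cite{BBFLX} and, as was shown very recently, for self-affine sets \cite{SA}. These results concern a single expanding or contracting system. We know of no earlier basic set for which \eqref{sum} was shown to fail.

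In this work we show that both forms of the Conjecture are false, that they already fail in dimension 3, and that no regularity assumption on the map or on its holonomies can restore them in general.

\subsection{The Results}
By a \textbf{horseshoe} we mean a locally maximal hyperbolic set on which the dynamics is conjugate to a full shift. In our examples $\Delta^s(p)$ is the set of points with the same future itinerary as $p$, and $\Delta^u(p)$ is the set of points with the same past itinerary. We write $\dim_H$, $\lbd$ and $\ubd$ for the Hausdorff, lower box and upper box dimensions.

\begin{maintheorem}\label{A}
For every integer $r\geq1$, every three-dimensional manifold has a $C^r$ diffeomorphism with a horseshoe $\Delta$ such that all unstable slices have the same Hausdorff and box dimension $u$, and
\begin{align}
\dim_H\Delta&>u+\sup_{p\in\Delta}\dim_H\Delta^s(p),\label{A1}\\
\lbd\Delta&>u+\sup_{p\in\Delta}\ubd\Delta^s(p).\label{A2}
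\end{align}
Moreover, there are $p,q\in\Delta$ with $\ubd\Delta^s(p)<\dim_H\Delta^s(q)$.
\end{maintheorem}

Thus \eqref{sum} fails at every point and for both notions of dimension, and it still fails if the slices are taken through different points or a supremum is taken over slices. Near $\Delta$ the map is a triangular skew-product, like the solenoids of \cite{HS,MPR,BS}, with constant rates and very strong contraction. Its base is a Cantor set instead of a circle.

The holonomies of a hyperbolic set are in general only H\"older continuous, and one might hope that this is the only obstruction. It is not. We call a horseshoe \textbf{affine} if, in a chart, it is the product of two self-affine Cantor sets and the diffeomorphism is $C^\infty$ and locally affine near it (see Lemma \ref{realization}). All its holonomies are translations.

\begin{maintheorem}\label{B}
For every $\epsilon>0$ there is an affine horseshoe $\Delta$, in some $\R^n$, such that for all $p\in\Delta$
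\[
\dim_H\Delta^s(p)=\dim_H\Delta^u(p)<\epsilon\qquad\text{and}\qquad\dim_H\Delta>1/\epsilon .
\]
\end{maintheorem}

So the Hausdorff dimensions of the slices give no upper bound for that of the set, unless the ambient dimension is also taken into account. For the upper box dimension, the inequality opposite to the one in Theorem \ref{A} also occurs.

\begin{maintheorem}\label{C}
There is an affine horseshoe $\Delta\subset\R^8$ such that for all $p\in\Delta$
\[
\ubd\Delta\leq\ubd\Delta^s(p)+\ubd\Delta^u(p)-\tfrac1{10}.
\]
\end{maintheorem}

\begin{remark}
The size of the local manifolds plays no role in the failure of \eqref{sum}. A compact piece of a stable or unstable manifold meets $\Delta$ inside finitely many of our slices, so the upper bounds for slices in Theorems \ref{A} and \ref{B} apply to it. In Theorem \ref{C}, every nonempty relatively open subset of a slice contains an affine copy of the slice.
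\end{remark}

\begin{remark}
Our examples are specially built and are not attractors. They do not contradict the Conjecture restricted to generic diffeomorphisms, a restriction that Hasselblatt and Schmeling allowed for, or restricted to attractors. We also do not decide whether Theorem \ref{A} holds for $r=\infty$.
\end{remark}

The idea of Theorem \ref{A} is the following. A symbol of the past is recorded in the weak stable coordinate only if a much longer block of special symbols comes after it. The past of a point has room for few such blocks, so they record little. But one long block in the future can record a long stretch of the past. We arrange that this happens at every scale on a large subset of $\Delta$, while no single stable slice gains as much from it.

Theorems \ref{B} and \ref{C} realize dynamically the classical examples of two sets that are large at complementary scales \cite[Chapter 7]{Falconer}. For Theorem \ref{B} we use the idea of Das and Simmons \cite{DS} of letting the distribution of the symbols vary periodically in logarithmic time. The new point is a sponge in which every such choice is very poor at infinitely many scales, although some are rich at half of all scales. Theorem \ref{C} rests on the phenomenon found in \cite{SA}, and what we add is that two such sets can be put out of phase.

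Section 2 collects the facts about dimension that we use and constructs the diffeomorphisms. Section 3 proves the Counting Lemma, the main estimate behind Theorem \ref{A}. Section 4 deduces the bounds for the slices, finds large subsets of the horseshoe and proves Theorem \ref{A}. Section 5 proves Theorems \ref{B} and \ref{C}.

\section{Preliminaries}

\subsection{Box counting dimension and Hausdorff dimension}
We use the maximum norm in $\R^n$. For a bounded set $X$, let $\cN(X,\delta)$ be the least number of cubes of side $\delta$ that cover $X$. The numbers $\lbd X$ and $\ubd X$ are the lower and upper limits of $\log\cN(X,\delta)/\log(1/\delta)$ as $\delta\to0$, and they can be computed along any geometric sequence of scales.

We use the following standard facts \cite{Falconer}. One has $\dim_H\leq\lbd\leq\ubd$, and none of these is increased by a Lipschitz map. The Hausdorff dimension of a countable union is the supremum of the dimensions of its terms. Also $\ubd(X\times Y)\leq\ubd X+\ubd Y$, and so the same bound holds for the sumset $X+Y$ of two subsets of $\R$.

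Lower bounds come from the \textbf{mass distribution principle}: let $\mu$ be a probability measure on $X$, $c>0$ and $0<\delta<1$. If every Borel set of diameter less than $c\delta^n$ has measure at most $\delta^{n(s-o(1))}$ as $n\to\infty$, then $\dim_HX\geq s$.

\subsection{Codification of the dynamics}
Let $\cA$ be a finite alphabet. For $\ua=(a_k)\in\cA^\Z$, the \textbf{future} of $\ua$ is $\ua^+=(a_0,a_1,\dots)$ and its \textbf{past} is $(a_{-1},a_{-2},\dots)$.

\begin{definition}
A \textbf{separated system} in $\R^l$ is a family $(g_a)_{a\in\cA}$ of affine maps, whose linear parts are diagonal with entries in $(0,1)$, together with a closed box $P$ such that the $g_a(P)$ are pairwise disjoint subsets of $P$. Its \textbf{attractor} is the set of limits $\lim_n g_{a_0}\circ\dots\circ g_{a_n}(0)$.
\end{definition}

After enlarging $P$ slightly, we may assume that the sets $g_a(P)$ lie in its interior.

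\begin{lemma}\label{realization}
Let $(g_a)$ and $(h_a)$ be separated systems in $\R^l$ and $\R^{l'}$ with the same alphabet, with boxes $P,Q$ and attractors $X,X'$. The map
\[
T_0(x,w)=(g_a^{-1}(x),h_a(w)),\qquad(x,w)\in g_a(P)\times Q,
\]
extends to a $C^\infty$ diffeomorphism of $\R^{l+l'}$ that is the identity outside a compact set. The set $X\times X'$ is a horseshoe for $T_0$, with stable slices $\{x\}\times X'$ and unstable slices $X\times\{w\}$.
\end{lemma}

\begin{proof}
The map sends the disjoint boxes $g_a(P)\times Q$ onto the disjoint boxes $P\times h_a(Q)$ by affine maps that preserve orientation. Enlarge the boxes slightly to smooth convex bodies that are still disjoint and have disjoint images. In dimension at least $2$, two orientation-preserving embeddings of a finite disjoint union of closed discs differ by a compactly supported diffeomorphism (the disc theorem, \cite[Chapter 8, \S3]{Hirsch}). This gives the extension.

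Let $V=\bigcup_ag_a(P)\times Q$. For each $\ua\in\cA^\Z$ there is exactly one point whose $k$-th iterate is in $g_{a_k}(P)\times Q$ for all $k\in\Z$, namely
\[
x=\lim_n g_{a_0}\circ\dots\circ g_{a_n}(0),\qquad w=\lim_n h_{a_{-1}}\circ\dots\circ h_{a_{-n}}(0).
\]
So the maximal invariant set of $V$ is $X\times X'$, it lies in the interior of $V$, and the dynamics on it is conjugate to the shift. The splitting $\R^l\oplus\R^{l'}$ is hyperbolic.
\end{proof}

A compactly supported diffeomorphism of $\R^n$ can be transported by a chart to any $n$-dimensional manifold, so we work in $\R^n$ from now on.

\subsection{The three-dimensional skew-product}
Fix $r\geq1$ and put $\eta=1/25$. Choose an integer $K\geq2$, and then a positive even integer $N$, such that
\begin{equation}\label{KN}
K^{6/K}(1+5/K)\leq2^{\eta}\qquad\text{and}\qquad(1+4/N)^{4rK}\leq2^\eta .
\end{equation}
Let $\cA=\{0,1,\dots,N+3\}$. We call $0,1,2,3$ \textbf{marks} and the other $N$ symbols \textbf{blanks}. Put
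\[
b=2(N+4),\qquad\lambda=b^{-4rK},\qquad u=\frac{\log(N+4)}{\log b},\qquad\tau=\frac{\log2}{\log(1/\lambda)} .
\]
The second condition in \eqref{KN} says that
\begin{equation}\label{cost}
\frac{\log N}{\log b}\geq u-\eta\tau .
\end{equation}
Finally choose $0<\kappa<\lambda$ with $\log(N+4)/\log(1/\kappa)\leq\eta\tau$.

Let $g_a(x)=(x+2a)/b$ and $P=[-\frac14,\frac54]$. The attractor $X$ of this system consists of the points $x(\omega)=\sum_{i\geq0}2\omega_ib^{-i-1}$, where $\omega=(\omega_0,\omega_1,\dots)$ is a sequence in $\cA$. It has Hausdorff and box dimension $u$. For a word $w$ of length $m$ write $g_w=g_{w_0}\circ\dots\circ g_{w_{m-1}}$. The intervals $g_w([0,1])$ have length $b^{-m}$ and are at mutual distance at least $b^{-m}$.

For a sequence $\omega$, let $\ell=\ell(\omega)$ be the number of marks before the first blank, and let $B=B(\omega)\leq\infty$ be the length of the first run of consecutive blanks. If there is no blank, put $\ell=\infty$ and $B=0$. For a blank $a$, put $c(a)=0$ if $a$ is even and $c(a)=2$ if $a$ is odd.

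\begin{definition}
The sequence $\omega$ is \textbf{active} if $\ell\geq1$ and $B\geq K\ell$. An active sequence is \textbf{matched} if
\[
\omega_{\ell-i}=c(\omega_{\ell-1+i^2})\qquad\text{for every $i\geq1$ with $i^2\leq\ell$}.
\]
\end{definition}

Define
\begin{equation}\label{Phi}
\Phi(\omega)=\begin{cases}
\lambda^{\lfloor B/K\rfloor}&\text{if $\omega$ is active, $\omega_0=1$ and $B<\infty$,}\\
\lambda^{3\ell}&\text{if $\omega$ is active and matched, and $\omega_0=2$,}\\
\lambda^{7\ell}&\text{if $\omega$ is active and $\omega_0=3$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The first line will produce \eqref{A2}, the second will produce \eqref{A1}, and the third will produce slices of different dimensions.

\begin{lemma}\label{smooth}
There is a $C^r$ function $F:\R\to[0,2\lambda]$, with bounded derivatives up to order $r$, such that $F(x(\omega))=\Phi(\omega)$ for all $\omega$.
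\end{lemma}

\begin{proof}
The nonzero values of $\Phi$ have the form $\lambda^d$ with $d\geq1$, and $\Phi(\omega)=\lambda^d$ implies $\ell\leq d$. In the first case of \eqref{Phi}, every sequence that agrees with $\omega$ in its first $\ell+B+1\leq d+K(d+1)$ symbols has the same value. In the second and third cases the first $(K+1)\ell$ symbols suffice. Hence $\{\Phi=\lambda^d\}$ is a union of cylinders of length $3Kd$. Let $W_d$ be the set of the corresponding words.

Take a $C^\infty$ function $\chi:\R\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $(-\frac12,\frac32)$, and put
\[
F=\sum_{d\geq1}\lambda^d\sum_{w\in W_d}\chi\circ g_w^{-1}.
\]
On $X$, the function $\chi\circ g_w^{-1}$ is the indicator of the cylinder of $w$, so $F(x(\omega))=\Phi(\omega)$. For fixed $d$ these functions have disjoint supports. Therefore the $d$-th term takes values in $[0,\lambda^d]$ and has $C^r$ norm at most $\|\chi\|_{C^r}\lambda^db^{3rKd}=\|\chi\|_{C^r}b^{-rKd}$. The series converges in $C^r$.
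\end{proof}

The map of Theorem \ref{A} is
\begin{equation}\label{T}
T(x,y,z)=\big(bx-2a,\ \lambda y+F(x),\ \kappa z+2a/b\big)\quad\text{on }g_a(P)\times[-1,1]\times P .
\end{equation}
For $\ua\in\cA^\Z$ and $k\geq1$ write $\omega^k=(a_{-k},a_{-k+1},\dots)$.

\begin{proposition}\label{horseshoe}
The map $T$ extends to a compactly supported $C^r$ diffeomorphism of $\R^3$. It has a horseshoe $\Delta$, whose point with itinerary $\ua$ has coordinates
\begin{equation}\label{coding}
x=x(\ua^+),\qquad y=\sum_{k\geq1}\lambda^{k-1}\Phi(\omega^k),\qquad z=\sum_{k\geq1}\kappa^{k-1}\frac{2a_{-k}}b .
\end{equation}
Every unstable slice has Hausdorff and box dimension $u$.
\end{proposition}

\begin{proof}
Let $T_0$ be given by Lemma \ref{realization} for $(g_a)$ and $h_a(y,z)=(\lambda y,\kappa z+2a/b)$, with $Q=[-4,4]\times P$. Let $T_1$ be the time-one map of the $C^r$ vector field $\lambda^{-1}F(x)\partial_y$, cut off outside a large box. Since $0\leq\lambda^{-1}F\leq2$, the diffeomorphism $T_0\circ T_1$ satisfies \eqref{T}.

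An orbit that stays in the boxes of \eqref{T} and has itinerary $\ua$ is the unique bounded solution of the recurrence \eqref{T}, and this solution is \eqref{coding}. Conversely, the points \eqref{coding} lie in the interior of those boxes. The coordinate $x$ determines the future and $z$ determines the past. So $\Delta$ is locally maximal and $T|_\Delta$ is conjugate to the shift.

For a fixed past, $z$ is constant and
\[
y=\sum_{k\geq1}\lambda^{k-1}F(g_{a_{-k}}\circ\dots\circ g_{a_{-1}}(x)),
\]
which is a $C^1$ function of $x$ with derivative bounded independently of the past. The tangent lines to these graphs form an invariant bundle, on which the $x$-component is multiplied by $b$. The $(y,z)$-plane is invariant and contracted. Hence $\Delta$ is hyperbolic. Each unstable slice is a Lipschitz graph over $X$, so it has dimension $u$.
\end{proof}

Let $Z$ be the set of values of $z$ in \eqref{coding}. By the choice of $\kappa$,
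\begin{equation}\label{Z}
\ubd Z\leq\eta\tau .
\end{equation}

\section{The Counting Lemma}

Let $\ua\in\cA^\Z$. We say that a time $k\geq1$ is \textbf{short} if $\omega^k$ is active and $B(\omega^k)<\infty$, and \textbf{long} if $\omega^k$ is active and $B(\omega^k)=\infty$. Only these times contribute to $y$. The main step towards Theorem \ref{A} is that, within any one stable slice, the short times contribute very little.

\begin{lemma}[Counting Lemma]\label{counting}
Fix a future $\ua^+$. The set $Y(\ua^+)$ of values taken by
\[
y_0=\sum_{k\ \mathrm{short}}\lambda^{k-1}\Phi(\omega^k),
\]
as the past varies, satisfies $\ubd Y(\ua^+)\leq\eta\tau$.
\end{lemma}

Throughout this section $\ua^+$ is fixed. Put $B_0=B(\ua^+)$ if this number is finite, and $B_0=0$ otherwise. Our covering estimate holds only at scales $\lambda^n$ with $n\geq B_0$. This lack of uniformity is what leaves room for \eqref{A2}.

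\subsection{Runs of blanks}
If $\omega^k$ is active, let $J_k\subset\Z$ be the set of indices of $\ua$ occupied by the first run of blanks of $\omega^k$. Since $\ell(\omega^k)\geq1$, it is a maximal interval of consecutive blanks of $\ua$, and
\begin{equation}\label{J}
\ell(\omega^k)=k+\min J_k,\qquad B(\omega^k)=\#J_k .
\end{equation}
All symbols with index in $[-k,\min J_k)$ are marks. It follows that
\begin{equation}\label{first}
\text{if $J_k$ meets $[0,\infty)$, then $J_k\cap[0,\infty)$ is the first run of blanks of $\ua^+$.}
\end{equation}

\begin{proposition}\label{few}
If $n\geq B_0$, then for every past there are at most $2n/K$ short times $k\leq n$.
\end{proposition}

\begin{proof}
The intervals $J_k$, for short $k\leq n$, are contained in $[-n,\infty)$, and any two are equal or disjoint. By \eqref{first}, their union has at most $n+B_0\leq2n$ elements. If $J_k=J$, then $1\leq k+\min J\leq\#J/K$ by \eqref{J} and the definition of an active sequence. So each interval $J$ arises from at most $\#J/K$ times $k$. Summing over the distinct intervals gives the result.
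\end{proof}

\subsection{Proof of the Counting Lemma}
\begin{proof}[Proof of Lemma \ref{counting}]
Let $n\geq B_0$. Given a past, we label some of the indices $-n,\dots,-1$. For each short time $k\leq n$:
\begin{itemize}
\item if $\Phi(\omega^k)\neq0$, the index $-k$ receives the label $a_{-k}\in\{1,2,3\}$;
\item if $\min J_k<0$, the index $\min J_k$ receives the label \emph{begin};
\item if $\max J_k<0$, the index $\max J_k$ receives the label \emph{end}.
\end{itemize}
No index receives two different labels, because $a_{-k}$ is a mark and the $J_k$ are maximal runs of at least $K\geq2$ blanks. By Proposition \ref{few}, at most $6n/K$ indices are labelled.

We claim that the labelling determines the sum of the terms of $y_0$ with $k\leq n$. The nonzero terms are those for which $-k$ has label $1$, $2$ or $3$, and the label tells which line of \eqref{Phi} applies. So by \eqref{J} it is enough to recover $J_k$ for such $k$. Now $\min J_k$ is the first index to the right of $-k$ labelled \emph{begin}. If there is none, then $\min J_k\geq0$, and it is determined by $\ua^+$ because of \eqref{first}. The same argument with the label \emph{end} recovers $\max J_k$. This proves the claim.

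By \eqref{KN}, the number of labellings is at most
\[
\sum_{i\leq6n/K}\binom ni5^i\leq K^{6n/K}\sum_{i=0}^n\binom ni\Big(\frac5K\Big)^i=\big(K^{6/K}(1+5/K)\big)^n\leq2^{\eta n}.
\]
Since $0\leq\Phi\leq\lambda$, the terms with $k>n$ add up to a number in $[0,\lambda^n]$. Therefore $\cN(Y(\ua^+),\lambda^n)\leq2^{\eta n}$ for all $n\geq B_0$, and the Lemma follows.
\end{proof}

\section{Consequences of the Counting Lemma}

For $m\geq1$, let $C_m$ be the set of sums $\sum_{i\in I}\lambda^i$, where $I$ is a set of nonnegative integers contained in one residue class modulo $m$. It is the union of $m$ self-similar Cantor sets, each of Hausdorff and box dimension $\tau/m$. Since $\lambda\leq1/4$, for arbitrary sets $I\neq I'$ of nonnegative integers we have
\begin{equation}\label{sep}
\Big|\sum_{i\in I}\lambda^i-\sum_{i\in I'}\lambda^i\Big|\geq\lambda^{j+1},\qquad\text{where }j=\min(I\triangle I').
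\end{equation}

\subsection{Stable slices}

\begin{proposition}\label{slices}
Let $p\in\Delta$ have future $\ua^+$. Then:
\begin{enumerate}[a)]
\item $\ubd\Delta^s(p)\leq(\frac38+2\eta)\tau$;
\item $\dim_H\Delta^s(p)\leq(\frac18+2\eta)\tau$;
\item if $B(\ua^+)<\infty$, then $\ubd\Delta^s(p)\leq2\eta\tau$;
\item if all symbols of $\ua^+$ are blanks, then $\dim_H\Delta^s(p)\geq\tau/8$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\Delta^s(p)$ as a subset of the $(y,z)$-plane. Write $y=y_0+y_2+y_3$, where for $j=2,3$ the number $y_j$ is the sum of $\lambda^{k-1}\Phi(\omega^k)$ over the long times with $a_{-k}=j$. The other long times contribute nothing.

If $B(\ua^+)<\infty$, there are no long times, by \eqref{first}. So $\Delta^s(p)\subset Y(\ua^+)\times Z$, and c) follows from the Counting Lemma and \eqref{Z}.

In general, all long times of a given sequence $\ua$ have the same run $J_k=[s,\infty)$, and $\ell(\omega^k)=k+s$. The nonzero terms of $y_2$ are thus of the form $\lambda^{4k+3s-1}$, and those of $y_3$ are of the form $\lambda^{8k+7s-1}$, with positive exponents. Hence $y_2\in C_4$, $y_3\in C_8$ and
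\[
\Delta^s(p)\subset\big(Y(\ua^+)+C_4+C_8\big)\times Z .
\]
This proves a).

Suppose that $y_2$ has infinitely many nonzero terms. Then $\omega^k$ is matched for arbitrarily large long times $k$, so
\[
a_{s-i}=c(a_{s-1+i^2})\qquad\text{for all }i\geq1 .
\]
Thus $\ua$ is determined by $s$ and $(a_i)_{i\geq s}$. As $\ua^+$ is fixed, there are only countably many such $\ua$. For all other sequences, $y_2$ is a finite sum of powers of $\lambda$ and so belongs to a fixed countable set. Therefore $\Delta^s(p)$ is covered by a countable set together with countably many translates of $(Y(\ua^+)+C_8)\times Z$. This proves b).

For d), take any past with symbols in $\{0,3\}$. Every $k\geq1$ is then long with $\ell(\omega^k)=k$, and $y=\sum_k(a_{-k}/3)\lambda^{8k-1}$. So the projection of $\Delta^s(p)$ to the $y$-axis contains a self-similar Cantor set of dimension $\tau/8$.
\end{proof}

\subsection{Subsets with large dimension}
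The points that are matched at all times were negligible in each slice. Taken together, they form a large set.

\begin{proposition}\label{largeH}
$\dim_H\Delta\geq u+(\frac14-\eta)\tau$.
\end{proposition}

\begin{proof}
Choose $a_0,a_1,\dots$ independently and uniformly among the blanks, and put $a_{-i}=c(a_{i^2-1})$ for $i\geq1$. Let $\mu$ be the law of the point of $\Delta$ with this itinerary. Every $\omega^k$ is active and matched, with $\ell(\omega^k)=k$, so
\[
y=\sum_{k\geq1}\frac{a_{-k}}2\,\lambda^{4k-1}.
\]

Let $n\geq1$ and $m=16rKn$, so that $b^{-m}=\lambda^{4n}$. Consider two of these points at distance less than $\lambda^{4n}$. Comparing their $x$-coordinates, we see that they have the same symbols $a_0,\dots,a_{m-1}$. Comparing their $y$-coordinates and using \eqref{sep}, we see that they have the same symbols $a_{-1},\dots,a_{-n}$. For $\sqrt m<i\leq n$, the symbol $a_{-i}$ fixes the parity of $a_{i^2-1}$, and $i^2-1\geq m$. Exactly half of the blanks are even. Hence every Borel set of diameter less than $\lambda^{4n}$ has $\mu$-measure at most $N^{-m}2^{-n+\sqrt m}$.

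Since $\sqrt m=o(n)$, the mass distribution principle gives $\dim_H\Delta\geq\frac{\log N}{\log b}+\frac\tau4$. We conclude by \eqref{cost}.
\end{proof}

For the box dimension we use different stable slices at different scales.

\begin{proposition}\label{largeB}
$\lbd\Delta\geq u+(\frac12-\eta)\tau$.
\end{proposition}

\begin{proof}
Let $n\geq1$ and $m=8rKn$, so that $b^{-m}=\lambda^{2n}$. Consider the $N^{m-1}2^n$ sequences such that:
\begin{itemize}
\item $a_i$ is a blank for $0\leq i<m$, $i\neq Kn$;
\item $a_{-1},\dots,a_{-n}\in\{0,1\}$;
\item all other symbols, including $a_{Kn}$, are $0$.
\end{itemize}
For $1\leq k\leq n$ we have $\ell(\omega^k)=k$ and $B(\omega^k)=Kn$, so $\omega^k$ is active and $\Phi(\omega^k)=a_{-k}\lambda^n$. For $k>n$ we have $\Phi(\omega^k)=0$. Thus
\[
y=\sum_{k=1}^na_{-k}\lambda^{n+k-1}.
\]
Two of these points with different futures have $x$-coordinates at distance at least $\lambda^{2n}$. Two with different pasts have $y$-coordinates at distance at least $\lambda^{2n}$, by \eqref{sep}. Hence $\cN(\Delta,\lambda^{2n}/2)\geq N^{m-1}2^n$ for every $n$, and $\lbd\Delta\geq\frac{\log N}{\log b}+\frac\tau2$. We conclude by \eqref{cost}.
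\end{proof}

\subsection{Proof of Theorem \ref{A}}
\begin{proof}[Proof of Theorem \ref{A}]
Take the horseshoe of Proposition \ref{horseshoe}, whose unstable slices have dimension $u$. Since $3\eta<1/8$, we have
\[
\tfrac18+2\eta<\tfrac14-\eta,\qquad\tfrac38+2\eta<\tfrac12-\eta,\qquad2\eta<\tfrac18 .
\]
Propositions \ref{slices}b) and \ref{largeH} now give \eqref{A1}, and Propositions \ref{slices}a) and \ref{largeB} give \eqref{A2}. For the last assertion, let $p$ and $q$ be the fixed points with constant itineraries $0$ and $4$, and apply Proposition \ref{slices}c) and d).
\end{proof}

\section{Affine horseshoes}

By Lemma \ref{realization}, Theorems \ref{B} and \ref{C} reduce to statements about products of two self-affine sets. The notation of this section is independent of that of Theorem \ref{A}.

\subsection{A small sponge with a large square}
Fix an even integer $d=2k$, an integer $R>3d$ and $\gamma\in(0,1)$. For $1\leq i,j\leq d$ put
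\[
c_{ij}=\begin{cases}R^7&\text{if }i<j,\\1&\text{if }i=j,\\R^{-5}&\text{if }i>j.\end{cases}
\]
Let $\theta=N^{-1/\gamma}$, where the integer $N$ is so large that
\begin{equation}\label{N}
\theta^{R^{-5}}\leq\frac1{2d},\qquad\theta\leq\frac1{2dN},\qquad d^{R^5}\leq N^{1/R}.
\end{equation}
For $j\in\{1,\dots,d\}$ and $v\in\{0,\dots,N-1\}$, define $g_{j,v}:\R^d\to\R^d$ by
\[
(g_{j,v}(x))_i=\theta^{c_{ij}}x_i+\frac{j-1}d+\delta_{ij}\frac v{dN},
\]
where $\delta_{ij}$ is the Kronecker symbol. In the coordinate $i$, these maps send $[0,1]$ to $d-1+N$ subintervals of $[0,1]$: one for each $j\neq i$, and one for each pair $(i,v)$. By \eqref{N}, these intervals are at mutual distance at least $1/(2dN)$. So $(g_{j,v})$ is a separated system. Let $A$ be its attractor.

\begin{theorem}\label{sponge}
We have
\[
\dim_HA\leq\gamma\Big(1+\frac{d+1}R\Big)\qquad\text{and}\qquad\dim_H(A\times A)\geq\gamma k\Big(1-\frac{3d}R\Big).
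\]
\end{theorem}

Each point of $A$ has a code $(j_n,v_n)_{n\geq1}$. We call $(j_n)$ its \textbf{schedule} and the $v_n$ its \textbf{digits}. Given a schedule, put
\[
t_j(n)=\#\{m\leq n:j_m=j\},\qquad X_i(n)=\sum_jc_{ij}t_j(n).
\]
The first $n$ maps of the code contract the coordinate $i$ by the factor $\theta^{X_i(n)}$. For an integer $S\geq1$, put
\[
D_i(S)=\{n\geq1:j_n=i,\ X_i(n-1)<S\},\quad I_i(S)=\#D_i(S),\quad I(S)=\sum_iI_i(S).
\]
If $n=\max D_i(S)$, then $I_i(S)=t_i(n)$ and $t_i(n)-1\leq X_i(n-1)<S$. In particular $I_i(S)\leq S$. Since $X_i(n)\geq R^{-5}n$, the sets $D_i(S)$ depend only on the first $R^5S$ terms of the schedule. The next lemma says that $I(S)$ is the number of digits that can be seen at scale $\theta^S$.

\begin{lemma}\label{visible}
Let $S\geq1$ be an integer.
\begin{enumerate}[a)]
\item The points of $A$ whose schedule begins with a given word of length $R^5S$ can be covered by $N^{I(S)}$ cubes of side $\theta^S$.
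\item Fix a schedule, and let $\mu$ be the law of the point with this schedule and independent uniform digits. Every Borel set of diameter less than $\theta^S/(2dN)$ has $\mu$-measure at most $N^{-I(S)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_i\leq R^5S$ be the first $n$ with $X_i(n)\geq S$. The first $n_i$ maps of the code confine the coordinate $i$ to an interval of length at most $\theta^S$. This interval depends only on $j_1,\dots,j_{n_i}$ and on the digits $v_n$ with $n\in D_i(S)$. This proves a).

Suppose that two points with the same schedule have different digits at some $n\in D_i(S)$, and take the least such $n$. Their $i$-th coordinates lie in the images of two different first-level intervals under one affine map of ratio $\theta^{X_i(n-1)}>\theta^S$. So the points are at distance at least $\theta^S/(2dN)$. The sets $D_i(S)$ are pairwise disjoint, and b) follows.
\end{proof}

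We first show that every schedule is poor at infinitely many scales.

\begin{proposition}\label{poor}
For every schedule there are infinitely many $S$ such that $I(S)\leq(1+d/R)S$.
\end{proposition}

\begin{proof}
Let $G(S)=\{i:I_i(S)\geq S/R\}$. We claim that
\begin{equation}\label{right}
i\in G(S)\ \text{ and }\ i'<i\quad\Longrightarrow\quad i'\notin G(R^6S).
\end{equation}
Let $n=\max D_i(S)$. Then $t_i(n)\geq S/R$, so $X_{i'}(n)\geq R^7t_i(n)\geq R^6S$. Hence every element of $D_{i'}(R^6S)$ is at most $n$. As $j_n=i\neq i'$ and $c_{ii'}=R^{-5}$, we obtain
\[
I_{i'}(R^6S)\leq t_{i'}(n-1)\leq R^5X_i(n-1)<R^5S,
\]
which is \eqref{right}.

Given $S_0$, consider the $d$ sets $G(R^{6m}S_0)$, $0\leq m<d$. If each had at least two elements, then by \eqref{right} their maxima would form a strictly increasing sequence of length $d$ in $\{2,\dots,d\}$, which is impossible. So $\#G(S)\leq1$ for some $S\geq S_0$, and for this $S$ we have $I(S)\leq S+dS/R$.
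\end{proof}

On the other hand, two schedules are enough for every scale to be rich for one of them.

\begin{proposition}\label{rich}
There are two schedules such that, for every integer $S\geq R^{12}$, at least one of them satisfies $I(S)\geq k(1-3d/R)S$.
\end{proposition}

\begin{proof}
For each $e\in\{0,8\}$ we build a schedule in rounds $\nu=1,2,\dots$. Write $U=R^{16\nu+e}$. Round $\nu$ consists of a run of $U_1$ letters $1$, then a run of $U_2$ letters $2$, and so on up to $d$, where
\[
U_i=U\ \text{ for }i\leq k,\qquad U_i=R^4U\ \text{ for }i>k .
\]

Let us bound $X_i$ just before the run of $i$ in round $\nu$. The earlier rounds have at most $2dR^{-12}U$ terms in total, and each contributes at most $R^7$. The earlier runs of round $\nu$ have at most $dU_i$ terms, and each contributes $R^{-5}$. So at this moment $X_i\leq3dR^{-5}U_i$.

During the run, $X_i$ increases by $1$ at each of the $U_i$ steps. Therefore, for $R^{-4}U_i\leq S\leq U_i$,
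\[
I_i(S)\geq S-3dR^{-5}U_i\geq(1-3d/R)S .
\]
This applies to the $k$ indices $i\leq k$ if $R^{-4}U\leq S\leq U$, and to the $k$ indices $i>k$ if $U\leq S\leq R^4U$. So the required inequality holds for
\[
R^{16\nu+e-4}\leq S\leq R^{16\nu+e+4}.
\]
As $\nu\geq1$ and $e\in\{0,8\}$ vary, these intervals cover $[R^{12},\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sponge}]
Put $s=\gamma(1+(d+1)/R)$, and let $A_S$ be the set of points of $A$ whose schedule satisfies $I(S)\leq(1+d/R)S$. By Lemma \ref{visible}a) and \eqref{N},
\[
\cN(A_S,\theta^S)\leq d^{R^5S}N^{(1+d/R)S}\leq\theta^{-sS}.
\]
By Proposition \ref{poor}, $A=\bigcup_{S\geq S_0}A_S$ for every $S_0$. For $s'>s$ the sum $\sum_{S\geq S_0}\theta^{(s'-s)S}$ tends to $0$ as $S_0\to\infty$. Hence $\dim_HA\leq s$.

Let $\mu$ and $\mu'$ be the measures of Lemma \ref{visible}b) for the two schedules of Proposition \ref{rich}. For $S\geq R^{12}$, a Borel subset of $A\times A$ of diameter less than $\theta^S/(2dN)$ has $(\mu\times\mu')$-measure at most
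\[
N^{-k(1-3d/R)S}=\theta^{\gamma k(1-3d/R)S}.
\]
The mass distribution principle gives the second inequality.
\end{proof}

\subsection{Two self-affine sets out of phase}
The existence of self-affine sets without box dimension is due to \cite{SA}, which also uses a one-parameter family in $\R^3$ and its lift to a separated system in $\R^4$. We claim no novelty for that fact. We need to know at which scales the sets are small, so we prove the required estimates in full.

Let $M=2^{10}$, $L=\operatorname{diag}(M^{-1},M^{-1},M^{-2})$ and $t\in(0,1)$. Take an alphabet $\cA=\cA_1\sqcup\cA_2$ with translation vectors $v_t(a)\in\R^3$ as follows:
\begin{itemize}
\item $\cA_1$ consists of the integer triples $(\alpha,\alpha',\zeta)$ with $0\leq\alpha,\alpha'<M$ and $0\leq\zeta<M^2$, with vector $(\alpha+t\alpha',0,\zeta)$;
\item $\cA_2$ consists of the integers $0\leq\beta<M$, with vector $(0,\beta,0)$.
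\end{itemize}
Let $E_t\subset[0,2]\times[0,1]^2$ be the set of all sums $\sum_{n\geq1}L^nv_t(a_n)$. Below, $C$ denotes absolute constants.

\begin{lemma}\label{scales}
\begin{enumerate}[a)]
\item If $t$ is irrational, then $\ubd E_t\geq5/2$.
\item If $p/q\in[0,1]$ is a fraction with $|t-p/q|\leq M^{-2m}$, then
\[
\cN(E_t,M^{-2m})\leq Cq\,(M^{2m})^{47/20}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Take a reduced fraction $p/q$ with $|t-p/q|<q^{-2}$ and $q$ arbitrarily large, and choose $m$ with $M^{m-1}<q\leq M^m$. Using $m$ letters of $\cA_1$, then $m$ letters of $\cA_2$, and then zero vectors, we see that $E_t$ contains the points
\[
\big(M^{-m}(n_1+tn_2),\ M^{-2m}n_3,\ M^{-2m}n_4\big)
\]
for all integers $0\leq n_1,n_3<M^m$, $0\leq n_2<q/2$ and $0\leq n_4<M^{2m}$. If $0<|n|<q/2$, the distance from $tn$ to $\Z$ is at least $1/q-|n|q^{-2}\geq1/(2q)$. So these points are at mutual distance at least $M^{-2m}/2$. There are at least $M^{5m-1}/2$ of them, and a) follows.

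b) Write $E_t=\Sigma+L^mE_t$, where $\Sigma$ is the set of sums of the first $m$ terms. Replacing $t$ by $p/q$ moves each such sum by at most $M^{-2m}$. After this change the first coordinate lies in $(qM^m)^{-1}\Z\cap[0,2]$. The last two coordinates together take at most $(M^2+M)^m\leq2^mM^{2m}$ values. Hence
\[
\cN(\Sigma,M^{-2m})\leq Cq\,2^mM^{3m}.
\]

Let $E'$ be the projection of $E_t$ to the first two coordinates. By the form of $L$, we have $\cN(L^mE_t,M^{-2m})\leq\cN(E',M^{-m})$. Specify which of the first $m$ letters belong to $\cA_1$; there are $2^m$ ways to do this. If $i$ of them do, then the possible first coordinates are covered by $C\min\{M^{2i},M^m\}\leq CM^{i+m/2}$ intervals of length $M^{-m}$, and the possible second coordinates by $M^{m-i}$ such intervals. So $\cN(E',M^{-m})\leq C2^mM^{3m/2}$.

Multiplying the two bounds gives $\cN(E_t,M^{-2m})\leq Cq\,4^mM^{9m/2}$. As $4=M^{1/5}$, this is b).
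\end{proof}

\subsection{Proof of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{B}]
We may suppose that $\epsilon<1$. In Theorem \ref{sponge} take $\gamma=\epsilon/2$, $k>4/\epsilon^2$ and $R=6d$. Then $\dim_HA<2\gamma=\epsilon$ and $\dim_H(A\times A)\geq\gamma k/2>1/\epsilon$. By Lemma \ref{realization}, $A\times A$ is an affine horseshoe, and all its stable and unstable slices are isometric to $A$.
\end{proof}

\begin{remark}
With $k=3$ and $R$ large, Theorem \ref{sponge} gives $\dim_H(A\times A)>2\dim_HA$. So \eqref{sum} fails for the Hausdorff dimension of an affine horseshoe in $\R^{12}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{C}]
Let $H=\#\cA$, and let $\iota:\cA\to\{0,\dots,H-1\}$ be a bijection. The maps
\[
(x,z)\mapsto\big(L(x+v_t(a)),\ H^{-20}z+\iota(a)/H\big),\qquad a\in\cA,
\]
form a separated system in $\R^4$, with box $[0,2]\times[0,1]^3$. Its attractor $\widehat E_t$ projects onto $E_t$, and is contained in the product of $E_t$ with a self-similar Cantor set of dimension $1/20$.

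For $e\in\{0,1\}$ let $t_e$ be the sum of $M^{-j!}$ over all $j\geq1$ with $j\equiv e\pmod 2$. These numbers are irrational, since their expansions in base $M$ are not eventually periodic. By Lemma \ref{scales}a),
\[
s_e:=\ubd\widehat E_{t_e}\geq5/2 .
\]
Let $\Delta=\widehat E_{t_0}\times\widehat E_{t_1}$. By Lemma \ref{realization} it is an affine horseshoe in $\R^8$, whose unstable and stable slices have upper box dimensions $s_0$ and $s_1$.

Given a large $m$, choose $j$ with $(j+1)!\leq3m<(j+2)!$, and let $e\equiv j\pmod2$. Truncating the series of $t_e$ after the term $M^{-j!}$ gives a fraction $p/q$ with
\[
q=M^{j!}\leq M^{3m/(j+1)}\qquad\text{and}\qquad|t_e-p/q|\leq2M^{-(j+2)!}\leq M^{-2m}.
\]
Since $j\to\infty$ with $m$, Lemma \ref{scales}b) gives
\[
\cN(\widehat E_{t_e},M^{-2m})\leq(M^{2m})^{\frac{47}{20}+\frac1{20}+o(1)}=(M^{2m})^{\frac{12}5+o(1)}.
\]
At the same scale, the other factor of $\Delta$ is covered by $(M^{2m})^{\max\{s_0,s_1\}+o(1)}$ cubes. This holds for every large $m$, so
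\[
\ubd\Delta\leq\max\{s_0,s_1\}+\tfrac{12}5\leq s_0+s_1-\tfrac1{10}.\qedhere
\]
\end{proof}

\end{document}
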